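\documentclass[11pt]{article}
\usepackage[margin=2.3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,booktabs}
\usepackage[round]{natbib}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{example}{Example}

\newcommand{\A}{\mathcal{A}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\prob}{\mathbb{P}}
\newcommand{\Aav}{\A^{\mathrm{av}}}
\newcommand{\Ali}{\A^{\mathrm{li}}}
\DeclareMathOperator{\BR}{BR}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}

\title{Mean-Based Algorithms in Repeated Price Competition:\\ Exact Limit Behavior and Equilibrium Learning without Symmetry}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
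\maketitle

\begin{abstract}
Mean-based algorithms, such as multiplicative weights, are a standard model of automated pricing. Bichler, Durmann, and Oberlechner proved that they converge to correlated rationalizable actions in every finite game. This guarantee is not tight. When two sellers of the same good have different costs, even the monopoly price can be rationalizable.

We determine exactly what mean-based learners can do in the long run. In every finite game, the possible limit sets of empirical play are precisely the chain transitive sets of the joint best-reply dynamics. This identifies the smallest sets of action profiles for time-average and for last-iterate convergence. In a Bertrand market with all-or-nothing demand, any number of firms, and arbitrary costs, it implies that the market price exceeds the second-lowest cost by at most two grid steps in almost all rounds. As a special case, we obtain the conjecture of Kolumbus and Nisan on first-price auctions.

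We also prove convergence to Nash equilibrium for asymmetric linear demand and for logit duopolies. Strategic complementarity alone does not suffice: we give a strictly supermodular $4\times4$ game in which discrete-time fictitious play never faces a tie and stays away from all Nash equilibria.
\end{abstract}

\section{Introduction}

Many prices in online markets are set by learning algorithms. Simulations show that some of these algorithms sustain supra-competitive prices without being designed to do so \citep{calvano}. Regulators and sellers would therefore like to know which algorithms can be relied on to compete, and in which markets.

A natural class to study is that of \emph{mean-based} algorithms \citep{braverman}, which rarely choose an action whose past rewards are clearly inferior. \citet{bdo} showed that in every finite game such algorithms converge to the correlated rationalizable set. In symmetric Bertrand games on suitable price grids this set is small, so prices become competitive.

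Competing firms seldom have equal costs, however. If an efficient firm serves the whole market, all prices of its rival earn zero, and all of them are best replies. The rival's highest price then justifies the monopoly price of the efficient firm. Rationalizability cannot tell whether learners compete in such a market. This leads to two questions. Which solution concept describes mean-based learning exactly? And in which pricing games does it lead to equilibrium?

\subsection{Contributions}

Our first contribution is a tight form of the theorem of \citet{bdo}. Theorem~\ref{thm:main} characterizes the possible limit sets of mean-based play in every finite game. Like the earlier theorem, it allows for noisy rewards and staggered entry. It also covers algorithms tuned to a fixed horizon. Corollary~\ref{cor:sets} derives the smallest sets of profiles to which all mean-based learners converge.

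Second, we remove symmetry from the guarantees for all three standard demand models. The main case is all-or-nothing demand, where eliminating strictly dominated prices does not suffice. Theorem~\ref{thm:homogeneous} gives a sharp bound on the market price for arbitrary costs. It implies a conjecture of \citet{kn} (Corollary~\ref{cor:auction}). Theorem~\ref{thm:differentiated} treats linear and logit demand.

Third, we show that equilibrium learning does not extend to all supermodular games. The counterexample in Theorem~\ref{thm:supermodular} applies to discrete-time fictitious play, for which this question has been open since \citet{krishna}. Table~\ref{tab:overview} gives an overview.

\begin{table}[h]
\centering\footnotesize
\begin{tabular}{lll}
\toprule
Game & Earlier guarantee for mean-based learners & This paper\\
\midrule
Any finite game & Play becomes correlated rationalizable & Exact limit sets\\
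All-or-nothing demand & Tied lowest costs, or convergence assumed & Any costs: price at most $c_2+2h$\\
Linear demand & Symmetric: two adjacent prices & Any firms: Nash equilibrium\\
Logit demand & Symmetric: close to equilibrium & Duopoly: Nash; any firms: within $O(h)$\\
Supermodular & Between the extreme equilibria & Nash convergence can fail\\
\bottomrule
\end{tabular}
\caption{Overview of results. Here $c_2$ is the second-lowest cost and $h$ is the grid step.}
\label{tab:overview}
\end{table}

\subsection{Organization of the Paper}

Section~\ref{sec:related} reviews earlier work, and Section~\ref{sec:model} sets up the model. Section~\ref{sec:results} states the results, and Section~\ref{sec:conclusions} discusses their limits. All proofs are in Appendix~\ref{app:proofs}.

\section{Related Work}\label{sec:related}

\subsection{Mean-Based Algorithms}

\citet{braverman} introduced the class and showed that it contains multiplicative weights, Follow-the-Perturbed-Leader, and Exp3. Building on \citet{feng}, \citet{deng} proved time-average convergence to Nash equilibrium in first-price auctions in which at least two bidders share the highest value. They also showed that the bids need not converge to equilibrium when the highest value is unique. \citet{bdo} extended the elimination argument to all finite games. \citet{nz} proved that a larger class of learners eliminates actions that are iteratively dominated by pure actions. These results bound the long-run behavior from outside and do not say which behavior is possible.

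\subsection{Algorithmic Pricing and Auctions}

No-regret learning alone permits high prices, with equal or unequal costs \citep{maiti}. Mean-based learners compete in symmetric Bertrand games \citep{arun,bdo}. In the symmetric logit duopoly their prices end up within two grid steps of the equilibrium \citep{nz}.

For two mean-based bidders with different values, \citet{kn} proved that a first-price auction yields the second-price outcome, up to discretization, \emph{if the empirical distribution of bids converges}. They conjectured that this hypothesis is unnecessary, at least for multiplicative weights. \citet{azl} recently addressed the corresponding question for online gradient ascent, and they describe the results for mean-based learners as partial.

\subsection{Learning in Games}

Chain transitive sets are the standard tool for perturbed best-reply processes. \citet{bhs} proved that limit sets of perturbed solutions of differential inclusions are internally chain transitive. \citet{lc} applied this to weakened fictitious play, and \citet{hsv} to time averages of the replicator dynamics. The forward direction of Theorem~\ref{thm:main} adapts their method. For the converse, \citet{bh} realized chain transitive sets of flows as limit sets of asymptotic pseudotrajectories. We need more, because our trajectory must be the running average of pure, nearly optimal actions. Algorithms that follow a schedule with a fallback were used by \citet{mp} to realize coarse correlated equilibria.

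In supermodular games, fictitious play converges if the equilibrium is unique \citep{mr}, under diminishing returns \citep{krishna,berger08}, and in $3\times3$ games \citep{hahn99}. \citet{berger07} proved convergence of a continuous-time version in nondegenerate $3\times m$ and $4\times4$ games. \citet{hahn08} claimed the general result, but \citet{berger09} showed that the proof is flawed. We know of no later resolution. Our counterexample combines the cycling of \citet{shapley} with the persistent miscoordination of \citet{fk}. It is similar in spirit to the embedding of arbitrary dynamics into competitive systems by \citet{smale}.

\section{Model}\label{sec:model}

\subsection{Basic Definitions and Notation}

A finite game has players $i=1,\dots,n$, action sets $\A_i$, profiles $\A=\prod_i\A_i$, and payoffs $u_i:\A\to\R$. We put $m=\sum_i|\A_i|$ and write $\|\cdot\|$ for the $\ell^1$ norm. For $Z\in\R_+^{\A}$ and $b\in\A_i$, let
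\[
u_i(b,Z)=\sum_{a\in\A}Z(a)\,u_i(b,a_{-i}),\qquad
g(a,Z)=\max_i\Big[\max_{b\in\A_i}u_i(b,Z)-u_i(a_i,Z)\Big].
\]
The \emph{gap} $g(a,Z)$ is nonnegative and positively homogeneous in $Z$. It is $\Lambda$-Lipschitz in $Z$, where $\Lambda=2\max_{i,a}|u_i(a)|$. The product set $\BR(Z)=\{a:g(a,Z)=0\}$ contains the joint best replies to $Z$.

In round $t=1,2,\dots$ the players choose a profile $a_t$. The vector $N_t\in\R_+^{\A}$ counts how often each profile has occurred in rounds $1,\dots,t$, and $z_t=N_t/t$ is the \emph{empirical distribution}. Play converges to a set $B\subseteq\A$ in \emph{time-average} if $z_t(B)\to1$ almost surely. It converges to $B$ in \emph{last-iterate} if $\prob(a_t\in B)\to1$.

Let $\F_t$ contain all actions and rewards up to round $t$. The reward $U_{i,t}(b)$ that action $b$ would earn is uniformly bounded and satisfies $\E[U_{i,t}(b)\mid\F_{t-1},a_t]=u_i(b,a_{-i,t})$. Player $i$ may have entered at a time $t_i\le1$ and collected bounded initial scores $S_{i,1}(b)$. The \emph{score} of $b$ in round $t$ is $S_{i,t}(b)=S_{i,1}(b)+\sum_{s=1}^{t-1}U_{i,s}(b)$, and its \emph{deficit} is $\max_{b'}S_{i,t}(b')-S_{i,t}(b)$.

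\begin{definition}[Mean-based Algorithm]
An algorithm of player $i$ is \emph{mean-based} if there is a sequence $\gamma_t\downarrow0$ such that $\prob(a_{i,t}=b\mid\F_{t-1})\le\gamma_t$ whenever the deficit of $b$ exceeds $\gamma_t(t-t_i)$.

A family of algorithms, one for each horizon $T$, is \emph{fixed-horizon mean-based} if there is $\gamma(T)\to0$ with the following property. For all $t\le T$ and all $b$, the event that $b$ has deficit above $\gamma(T)T$ and is chosen in round $t$ has probability at most $\gamma(T)$.
\end{definition}

The first notion is that of \citet{deng} and \citet{bdo}. The second is implied by the definition of \citet{braverman}, which \citet{kn} use. By taking maxima, we may assume that all players share the same $\gamma$.

\subsection{Bertrand Competition}

Firm $i$ has marginal cost $c_i$, sets a price $a_i$, and earns $u_i(a)=(a_i-c_i)d_i(a)$. There are $n\ge2$ firms.

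\paragraph{All-or-nothing demand.}
Prices lie on a finite grid $P$ whose neighboring points are at most $h$ apart. The firms with the lowest price $p$, the \emph{market price}, share the demand $D(p)\ge0$ equally. The function $D$ is nonincreasing. We order the firms so that $c_1\le c_2\le\dots\le c_n$ and put $\pi_i(p)=(p-c_i)D(p)$. Each $\A_i\subseteq P$ contains all grid prices above $c_i$ and may contain others. We assume that there is a lowest grid price $q$ above $c_2$, that $q\le c_2+h$, and that $D(q)>0$.

Let $p^-$ be the next grid price below $p$, and define
\[
\bar p=\max\big(\{q\}\cup\{p\in P: p>q,\ \pi_2(p)>0,\ \pi_2(p)\ge2\pi_2(p^-)\}\big).
\]
A price in the second set satisfies $p-c_2\ge2(p-h-c_2)$. Hence $\bar p\le c_2+2h$.

\paragraph{Linear demand.}
Here $d_i(a)=\alpha_i-\beta_ia_i+\frac{\chi}{n-1}\sum_{j\ne i}a_j$ with $0<\chi<\beta_i$.

\paragraph{Logit demand.}
Here $d_i(a)=w_i(a_i)/(w_0+\sum_jw_j(a_j))$, where $w_i(p)=e^{(\alpha_i-p)/\mu}$ and $\mu,w_0>0$. Every firm has a price above its cost.

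\smallskip
With linear and logit demand, each firm may have its own finite grid $\A_i$.

\subsection{Solution Concepts}

The \emph{correlated rationalizable set} $\bar\A=\prod_i\bar\A_i$ is the largest product set in which every action is a best reply to some distribution on $\bar\A_{-i}$ \citep{bd}. This concept does not ask how the justifying belief could arise. The concepts below require the belief to be a history of best replies.

\begin{definition}[Best-reply Path]
A \emph{best-reply path} on a compact interval $I\subset[0,\infty)$ is a Lipschitz map $Z:I\to\R_+^{\A}$ with $\|Z(\tau)\|=\tau$ and $\dot Z(\tau)\in\Delta(\BR(Z(\tau)))$ for almost all $\tau$. The \emph{reachable set} $\W$ consists of the endpoints $Z(1)$ of best-reply paths on $[0,1]$.
\end{definition}

In logarithmic time, $x(s)=e^{-s}Z(e^s)$ solves the joint best-reply dynamics $\dot x\in\Delta(\BR(x))-x$. A \emph{step} is a best-reply path on $[1,2]$. It \emph{starts} at $Z(1)$ and \emph{ends} at $Z(2)/2$. It \emph{lies in} $K$ if $Z(\tau)/\tau\in K$ for all $\tau$.

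\begin{definition}[Chain Transitive Set]
An \emph{$\varepsilon$-chain} from $z$ to $z'$ is a nonempty finite sequence of steps. The first starts within $\varepsilon$ of $z$, each later one starts within $\varepsilon$ of the end of its predecessor, and the last ends within $\varepsilon$ of $z'$. A nonempty compact set $K\subseteq\Delta(\A)$ is \emph{chain transitive} if, for all $z,z'\in K$ and $\varepsilon>0$, there is an $\varepsilon$-chain from $z$ to $z'$ whose steps lie in $K$.
\end{definition}

This is a fixed-step form of internal chain transitivity \citep{bhs}. If $\supp z\subseteq\BR(z)$, then $\tau\mapsto\tau z$ is a best-reply path and $\{z\}$ is chain transitive. In particular, this holds for every Nash equilibrium. With $C$ denoting the union of all chain transitive sets, we define
\[
\Aav=\bigcup_{z\in C}\supp z,\qquad \Ali=\bigcup_{z\in C}\BR(z).
\]

\section{Convergence of Mean-Based Algorithms}\label{sec:results}

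\subsection{General Games}

\begin{theorem}[Exact limit behavior]\label{thm:main}
Consider any finite game.
\begin{enumerate}
\item[(a)] If all players use mean-based algorithms, then almost surely the set of limit points of $(z_t)$ is chain transitive and contained in $\W$. Conversely, every chain transitive set is the set of limit points of $(z_t)$ under some deterministic mean-based algorithms.
\item[(b)] If all players use fixed-horizon mean-based algorithms, then $\dist(z_T,\W)\to0$ in probability. Conversely, every $z\in\W$ is the limit of $z_T$ under some deterministic algorithms of this kind.
\end{enumerate}
\end{theorem}

The forward statements hold with noisy rewards and staggered entry. The converses use exact rewards, full feedback, and a common start.

\begin{corollary}[Optimal convergence guarantees]\label{cor:sets}
The smallest set to which all mean-based learners converge in time-average is $\Aav$. The smallest set to which they all converge in last-iterate is $\Ali$. Moreover,
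\[
\Aav\subseteq\Ali\subseteq\bar\A,
\]
and almost surely only $O(1+\sum_{t\le T}\gamma_t)$ of the first $T$ rounds lie outside $\Ali$.
\end{corollary}

The inclusions recover both convergence statements of \citet{bdo}. The constant in the last bound is random. Its order cannot be improved in any game with a non-rationalizable action, since uniform exploration at rate $\gamma_t$ is allowed. The next result shows that, in duopolies, also requiring no regret does not restrict the limit behavior of the individual price distributions.

\begin{proposition}\label{prop:noregret}
Let $n=2$ and let $K$ be chain transitive. There are algorithms that are both mean-based and no-regret, under which the limit points of the pair of marginals of $z_t$ are exactly the pairs of marginals of points in $K$.
\end{proposition}

\subsection{All-or-Nothing Demand}

We say that a property of profiles holds \emph{in the long run} if it holds on the support of every $z\in\W$. By Theorem~\ref{thm:main}, it then holds in a fraction of rounds that tends to one. The convergence is almost sure for mean-based algorithms and in probability for fixed-horizon ones.

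\begin{theorem}[Arbitrary costs]\label{thm:homogeneous}
Consider all-or-nothing demand.
\begin{enumerate}
\item[(a)] In the long run, the market price is at most $\bar p\le c_2+2h$.
\item[(b)] Suppose that firms $2,\dots,n$ can only charge prices above $c_2$, and that
\[
\pi^*:=\max_{p\in\A_1,\,p<q}\pi_1(p)>\tfrac12\max_{p\in P,\,q\le p\le\bar p}\pi_1(p).
\]
Then in the long run firm $1$ serves the whole market, at a price below $q$ that earns $\pi^*$.
\end{enumerate}
\end{theorem}

The bound in (a) is sharp. In a symmetric duopoly with cost $c$, constant demand, and a uniform grid through $c$, the profile $(c+2h,c+2h)$ is a Nash equilibrium. The inequality in (b) holds whenever $c_2-c_1\ge4h$ and the grid extends below $q$.

\begin{example}\label{ex:monopoly}
Let $D(p)=1-p$, $c_1=0$, $c_2=0.1$, $\A_1=\{0.01,\dots,0.99\}$, and $\A_2=\{0.11,\dots,0.99\}$. By Theorem~\ref{thm:homogeneous}(b), firm $1$ sells at exactly $0.10$ in almost all rounds.

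Now let $z$ put mass $0.64$ on $(0.10,0.11)$ and mass $0.36$ on $(0.10,0.99)$. Every price of firm $2$ earns zero against $z$. The best replies of firm $1$ are $0.10$ and the monopoly price $0.50$, which both earn $0.09$. Thus $\{z\}$ is chain transitive, and $(0.50,0.99)\in\Ali\subseteq\bar\A$. Rationalizability therefore does not exclude the monopoly outcome. The example also shows that Theorem~\ref{thm:homogeneous} cannot be strengthened to last-iterate convergence.
\end{example}

A first-price auction is a Bertrand game with $D\equiv1$: subtract values and bids from a constant to obtain costs and prices. The next statement is therefore the conjecture of \citet{kn}, for all mean-based algorithms.

\begin{corollary}[Second-price outcome]\label{cor:auction}
Let $n=2$ and $D\equiv1$. Let $P$ be a uniform grid with step $h$ that contains $c_1$ and $c_2$, and let $\A_i=\{p\in P:p\ge c_i\}$. In the long run, the market price lies in $[c_2-h,c_2+2h]$. If $c_2-c_1\ge5h$, then in the long run firm $1$ charges $c_2-h$ or $c_2$, and the market share of firm $2$ is at most $h/(c_2-c_1)$ under every $z\in\W$.
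\end{corollary}

The bound on the share is attained by a Nash equilibrium. In it, firm $1$ charges $c_2$, and firm $2$ charges $c_2$ with probability $2h/(c_2-c_1)$ and $c_2+h$ otherwise. If firm $2$ cannot price at cost, its share vanishes by Theorem~\ref{thm:homogeneous}(b).

\subsection{Linear and Logit Demand}

\begin{theorem}[Differentiated goods]\label{thm:differentiated}
Let the firms have arbitrary costs and demand parameters and use mean-based algorithms.
\begin{enumerate}
\item[(a)] With linear demand and any $n$, or with logit demand and $n=2$, the marginals of $z_t$ converge almost surely to the set of Nash equilibria of the discrete game.
\item[(b)] With linear or logit demand and any $n$, let $p^*$ be the equilibrium of the game with continuous prices. Suppose that each grid has gaps of at most $h$ and that $\min\A_i\le p_i^*\le\max\A_i$. Then play converges, in time-average and in last-iterate, to the profiles with $|a_i-p_i^*|\le h/(1-\kappa)$ for all $i$. Here $\kappa=\frac12$ for linear demand, and $\kappa=1-w_0/(w_0+\sum_jw_j(c_j))$ for logit demand.
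\end{enumerate}
\end{theorem}

The linear case of (a) uses the potential argument of \citet{ms}. Logit games have no exact potential in general \citep{bdo}, and we use a logarithmic Lyapunov function instead. Part (b) is a routine dominance argument in the style of \citet{mr}; for the symmetric logit duopoly, \citet{nz} obtain the constant $2$. The restriction to two logit firms in (a) is necessary.

\begin{example}
Take three logit firms with zero costs, prices $\{3,5\}$, $\alpha_i=5$, $\mu=2/\ln2$, and $w_0=1$. If $k$ rivals charge $5$, the gain from charging $5$ instead of $3$ is $\frac5{6-k}-\frac6{7-k}$. For $k=0,1,2$ this equals $-\frac1{42}$, $0$, and $\frac1{20}$.

Let $z$ put mass $\frac7{31}$ on each profile with one high price and mass $\frac{10}{93}$ on each profile with two. Every firm is indifferent against $z$, so $\{z\}$ is a possible limit set. Each marginal puts probability $\frac{41}{93}$ on the high price. Against independent rivals with these marginals, the gain is $(41^2/20-52^2/42)/93^2>0$. Hence the marginals are not a Nash equilibrium.
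\end{example}

\subsection{Supermodular Games}

A two-player game with ordered actions is \emph{strictly supermodular} if each player's gain from raising her action is strictly increasing in the other's action. In \emph{fictitious play}, both players simultaneously choose $a_{t+1}\in\BR(z_t)$ in every round. This is a mean-based algorithm.

\begin{theorem}\label{thm:supermodular}
There is a strictly supermodular $4\times4$ game and an initial profile from which fictitious play always has unique best replies, and no limit point of the marginals of $z_t$ is a Nash equilibrium. The game can be taken to be a Bertrand duopoly with substitute goods. In the same game, there are mean-based no-regret algorithms under which no limit point of the marginals is a Nash equilibrium either.
\end{theorem}

\section{Conclusions}\label{sec:conclusions}

The long-run behavior of mean-based learners is described exactly by the chain transitive sets of the best-reply dynamics. The difference from rationalizability matters in pricing. With unequal costs, monopoly prices can be rationalizable, yet mean-based sellers charge them only in a vanishing fraction of rounds.

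Three limitations remain. First, our arguments use compactness and give no bound on the time until the limit behavior sets in, whereas \citet{bdo} give an explicit bound for reaching the larger set $\bar\A$. Second, the converse in Theorem~\ref{thm:main} concerns the whole class, and a particular algorithm may reach fewer limit sets. Third, the game in Theorem~\ref{thm:supermodular} is symmetric up to relabeling, and the proof uses simultaneous updates. We do not settle fictitious play in supermodular games with generic payoffs, with alternating updates, or in continuous time with isolated switches.

\appendix

\section{Proofs}\label{app:proofs}

\subsection{Convergence with Mean-Based Algorithms}

\subsubsection{Proof Sketch}

Step~1 shows that mean-based play has a small total gap. Step~2 rescales time and deduces that long stretches of play are close to best-reply paths. This gives the forward statements of Theorem~\ref{thm:main}. Step~3 turns chains into actual play. The jumps of a chain add up to $o(t)$ by time $t$, which is within the tolerance of a mean-based algorithm.

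\subsubsection{Step 1: Mean-Based Play Has a Small Total Gap}

Put $\Gamma_T=T^{-2}\sum_{t\le T}g(a_t,N_{t-1})$.

\begin{lemma}\label{lem:gap}
Under mean-based algorithms, $\Gamma_T\to0$ almost surely. Under fixed-horizon mean-based algorithms, $\E\Gamma_T\to0$.
\end{lemma}

\begin{proof}
Let $\xi_t=\max_{i,b}|S_{i,t}(b)-u_i(b,N_{t-1})|$. Each difference is a bounded initial term plus a martingale with bounded increments. Hence $\xi_t/t\to0$ almost surely, and $\E\xi_t=O(\sqrt t)$.

Let $\theta_t=\gamma_t(t-\min_it_i)$ in the first case and $\theta_t=\gamma(T)T$ in the second. Let $X_t$ indicate that some player chooses an action with deficit above $\theta_t$ in round $t$. Then
\[
g(a_t,N_{t-1})\le\theta_t+2\xi_t+\Lambda tX_t .
\]
In the first case, $\E[X_t\mid\F_{t-1}]\le m\gamma_t\to0$. The strong law for bounded martingale differences gives $T^{-1}\sum_{t\le T}X_t\to0$ almost surely. In the second case, $\E X_t\le m\gamma(T)$. Summing the displayed inequality proves both claims.
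\end{proof}

\subsubsection{Step 2: Rescaled Play Follows Best-Reply Paths}

\begin{lemma}\label{lem:compact}
Let $Z^k:I\to\R_+^{\A}$ be Lipschitz maps on a compact interval, with $\|Z^k(\tau)\|=\tau$ and $\dot Z^k(\tau)\in\Delta(\A)$ almost everywhere. Suppose that
\begin{equation}\label{eq:error}
\int_I\sum_a\dot Z^k(\tau)(a)\,g(a,Z^k(\tau))\,d\tau\longrightarrow0 .
\end{equation}
Then a subsequence converges uniformly to a best-reply path. In particular, the set of steps and the set $\W$ are compact.
\end{lemma}

\begin{proof}
The maps are bounded and $1$-Lipschitz. Along a subsequence, $Z^k\to Z$ uniformly and $\dot Z^k\to\dot Z$ weakly in $L^2$. Since $\Delta(\A)$ is closed and convex, $\dot Z\in\Delta(\A)$ almost everywhere. The functions $g(a,Z^k(\cdot))$ converge uniformly, so the integrals in \eqref{eq:error} converge to the corresponding integral for $Z$. That integral is zero and has a nonnegative integrand. Hence $\dot Z(\tau)$ is supported on $\BR(Z(\tau))$ almost everywhere.
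\end{proof}

\begin{proof}[Proof of the forward statements of Theorem~\ref{thm:main}]
Interpolate $N_t$ linearly to obtain $N(s)$ for real $s\ge0$, and put $Z^s(\tau)=N(s\tau)/s$. On $[0,\bar\tau]$, the integral in \eqref{eq:error} for $Z^s$ equals
\begin{equation}\label{eq:scaled}
s^{-2}\int_0^{s\bar\tau}g(a_{\lceil r\rceil},N(r))\,dr\le s^{-2}\big(T^2\Gamma_T+\Lambda T\big),\qquad T=\lceil s\bar\tau\rceil .
\end{equation}

Take $\bar\tau=1$ and $s=T$. By Lemma~\ref{lem:compact}, every sequence of finite plays with $T\to\infty$ and $\Gamma_T\to0$ has a subsequence along which $z_T=Z^T(1)$ converges to a point of $\W$. So for each $\varepsilon>0$ there is $\eta>0$ such that $T\ge1/\eta$ and $\Gamma_T\le\eta$ imply $\dist(z_T,\W)<\varepsilon$. With Lemma~\ref{lem:gap}, this proves both claims about $\W$.

Now fix an infinite play with $\Gamma_T\to0$, and put $z(s)=N(s)/s$. For $s\le s'$ we have $\|z(s)-z(s')\|\le2\ln(s'/s)$. Hence $z(s)$ and $z_t$ have the same nonempty compact set $L$ of limit points. Apply \eqref{eq:scaled} with $\bar\tau=2$. Every sequence $s_k\to\infty$ has a subsequence along which $Z^{s_k}$ converges uniformly on $[1,2]$ to a step $Z$. This step lies in $L$, because $Z(\tau)/\tau=\lim_kz(s_k\tau)$. Therefore, given $\varepsilon>0$, for every large $s$ the map $Z^s$ is within $\varepsilon$ of a step in $L$, uniformly on $[1,2]$.

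Let $z,z'\in L$. Choose a large $s$ with $\|z(s)-z\|\le\varepsilon$. Then choose $s'$ with $\|z(s')-z'\|\le\varepsilon$ and $k:=\lfloor\log_2(s'/s)\rfloor\ge1/\varepsilon$. Put $s_j=s(s'/s)^{j/k}$. Since $2\le s_{j+1}/s_j\le2^{1+1/k}$, we have $\|z(2s_j)-z(s_{j+1})\|\le2\varepsilon$. The step that approximates $Z^{s_j}$ starts within $\varepsilon$ of $z(s_j)$ and ends within $\varepsilon$ of $z(2s_j)$. For $j=0,\dots,k-1$, these steps form a $4\varepsilon$-chain in $L$ from $z$ to $z'$.
\end{proof}

\subsubsection{Step 3: Every Chain Transitive Set Occurs}

Call a sequence of profiles $(a_t)$ a \emph{schedule} if $g(a_t,N_{t-1})=o(t)$. Every schedule is generated by deterministic mean-based algorithms. To see this, choose $\gamma_t\downarrow0$ with $g(a_t,N_{t-1})\le\gamma_t(t-1)$. Player $i$ plays $a_{i,t}$ if its deficit is at most $\gamma_t(t-1)$, and otherwise plays an action with the highest score. This rule is mean-based against all opponents. By induction, the rules together produce the schedule.

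\begin{proof}[Proof of the converses in Theorem~\ref{thm:main}]
(a) Let $K$ be chain transitive. Choose a sequence $(y_l)$ in $K$ that accumulates at every point of $K$, and concatenate $(1/l)$-chains in $K$ from $y_l$ to $y_{l+1}$. This gives steps $Z^0,Z^1,\dots$ in $K$ whose starting points accumulate at every point of $K$. The distance $\varepsilon_j$ between the end of $Z^{j-1}$ and the start of $Z^j$ tends to zero. Define
\[
Y(\tau)=2^jZ^j(2^{-j}\tau)\qquad\text{for }2^j\le\tau<2^{j+1}.
\]
The set of limit points of $Y(t)/t$ along the integers is $K$. The map $Y$ jumps by $2^j\varepsilon_j$ at time $2^j$. Elsewhere it is $1$-Lipschitz, and $\sigma(\tau):=\dot Y(\tau)\in\Delta(\BR(Y(\tau)))$ almost everywhere.

Put $\rho_1=Y(1)$ and $\rho_t=\int_{t-1}^t\sigma(\tau)\,d\tau\in\Delta(\A)$ for $t\ge2$. Then
\[
\Big\|\sum_{s\le t}\rho_s-Y(t)\Big\|\le\sum_{j\ge1:\,2^j\le t}2^j\varepsilon_j=o(t).
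\]
Draw $a_t\sim\rho_t$ independently. By the strong law of large numbers, some realization satisfies $\|N_t-Y(t)\|=o(t)$ and $\rho_t(a_t)>0$ for all $t$. Fix it. Its set of limit points is $K$. For $t\ge2$ we have $a_t\in\BR(Y(\tau))$ for some $\tau\in(t-1,t)$. Hence
\[
g(a_t,N_{t-1})\le\Lambda\big(1+\|N_{t-1}-Y(t-1)\|\big)=o(t),
\]
and the realization is a schedule.

(b) Let $Z$ be a best-reply path on $[0,1]$ with $Z(1)=z$. For horizon $T$, draw $a_t$ independently from $\rho_t=T\big(Z(t/T)-Z((t-1)/T)\big)$. By Kolmogorov's maximal inequality, some realization with $\rho_t(a_t)>0$ for all $t$ satisfies $\max_{t\le T}\|N_t-TZ(t/T)\|=O(\sqrt T)$. As in (a), $g(a_t,N_{t-1})=O(\sqrt T)$ uniformly in $t$. The same decision rule, with a tolerance $\gamma(T)T=O(\sqrt T)$, generates this sequence, and $z_T\to z$.
\end{proof}

\subsubsection{Time-Average and Last-Iterate Convergence}

\begin{proof}[Proof of Corollary~\ref{cor:sets}]
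Almost surely, the limit set $L$ is chain transitive. All its points are supported on $\Aav$, so $z_t(\Aav)\to1$. Conversely, let $a\in\supp z$ for some $z$ in a chain transitive set $K$. A schedule with limit set $K$ has $\limsup_tz_t(a)>0$, so $a$ cannot be omitted.

For $a\notin\Ali$, the function $g(a,\cdot)$ is positive on the compact set $L$. Hence there is a random $\eta>0$ such that eventually $g(a,N_{t-1})\ge\eta t$ for all $a\notin\Ali$. Since $\xi_t=o(t)$, each such profile eventually contains an action whose deficit exceeds the mean-based tolerance. So almost surely
\[
\prob(a_t\notin\Ali\mid\F_{t-1})\le m\gamma_t\qquad\text{for all large }t.
\]
Dominated convergence gives last-iterate convergence. For the count of rounds we use L\'evy's extension of the Borel--Cantelli lemmas \citep[Theorem~12.15]{williams}. It states that adapted events occur finitely often where their conditional probabilities are summable, and that elsewhere their count is asymptotic to the sum of these probabilities. This gives the stated bound.

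Conversely, let $a\in\BR(z)$ for some $z$ in a chain transitive set $K$, and take a schedule with limit set $K$. Choose an infinite set of rounds of density zero along which $z_{t-1}\to z$, and replace $a_t$ by $a$ in these rounds. The counts change by $o(t)$, so the result is again a schedule. It plays $a$ infinitely often, so $a$ cannot be omitted from $\Ali$.

The rounds outside $\Ali$ have density zero, so the minimality of $\Aav$ gives $\Aav\subseteq\Ali$. Let $B_i$ be the projection of $\Ali$ to $\A_i$. Each action in $B_i$ is a best reply to some $z\in C$, and $\supp z\subseteq\Aav\subseteq\prod_jB_j$. The maximality of $\bar\A$ now gives $\Ali\subseteq\prod_jB_j\subseteq\bar\A$.
\end{proof}

\subsubsection{Extension: No-Regret Algorithms}

\begin{proof}[Proof of Proposition~\ref{prop:noregret}]
Repeat the construction in Step~3, with $\sigma(\tau)$ replaced by the product $\sigma'(\tau)$ of its two marginals. This distribution is still supported on the product set $\BR(Y(\tau))$. With two players, $g$ depends only on the marginals of its second argument. We therefore obtain a schedule whose marginal counts are within $o(t)$ of those of $Y(t)$. By the strong law, we may also require that $\sum_{s\le t}u_i(a_s)=\int_1^t\E_{\sigma'(\tau)}u_i\,d\tau+o(t)$ for both players.

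Let $V_i(\tau)=\max_bu_i(b,Y(\tau))$. For almost all $\tau$, every maximizer $b$ satisfies $\dot V_i(\tau)=u_i(b,\sigma(\tau))$, because the nonnegative function $V_i-u_i(b,Y)$ vanishes at $\tau$. Averaging over the $i$-th marginal of $\sigma(\tau)$ gives $\dot V_i(\tau)=\E_{\sigma'(\tau)}u_i$. The jumps of $V_i$ up to time $t$ total $o(t)$. Hence the regret along the schedule is $o(t)$.

Each player follows the schedule until the first round $t_0$ in which her reward vector differs from the scheduled one. Afterwards she chooses $b$ with probability proportional to $\exp(\eta_tS_{i,t}(b))$, where $\eta_t=t^{-1/2}$. The second rule is mean-based with $\gamma_t=O(t^{-1/4})$, so the combined algorithm is mean-based.

For the regret we use the standard potential argument \citep[Chapter~2]{cbl}. The function $\Psi_\eta(S)=\eta^{-1}\ln\big(|\A_i|^{-1}\sum_be^{\eta S(b)}\big)$ is nondecreasing in $\eta$ and lies between $\max S-\eta^{-1}\ln|\A_i|$ and $\max S$. By Hoeffding's lemma, the expected reward in round $t>t_0$ is at least $\Psi_{\eta_t}(S_{i,t+1})-\Psi_{\eta_t}(S_{i,t})-O(\eta_t)$. Summing, the expected reward in rounds $t_0+1,\dots,T$ is at least $\max S_{i,T+1}-\max S_{i,t_0+1}-O(\sqrt T)$. The expected regret is therefore $o(T)$, uniformly in $t_0$.
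\end{proof}

\subsection{Bertrand Competition with All-or-Nothing Demand}

Fix $z\in\W$ and a best-reply path $Z$ on $[0,1]$ with $Z(1)=z$. In this subsection, the score of price $p$ is $S_i(p,\tau)=u_i(p,Z(\tau))$. It is nonnegative and nondecreasing in $\tau$ if $p>c_i$, and nonpositive otherwise.

We discard a null set of times so that, at all remaining times, $\dot Z(\tau)(a)>0$ implies both $a\in\BR(Z(\tau))$ and $Z(\tau)(a)>0$. The second property can be arranged because $\dot Z(\tau)(a)=0$ almost everywhere on the initial interval where $Z(\tau)(a)=0$. We say that $a$ is \emph{played} at such a time if $\dot Z(\tau)(a)>0$. Every profile in $\supp z$ is played at some time.

Let $H$ be the set of profiles in which all prices are at least $q$, and put
\[
\tau_0=\max\{\tau\in[0,1]:Z(\tau)(H)=0\}.
\]
No profile in $H$ is played up to time $\tau_0$. For $\tau>\tau_0$, both $S_1(q,\tau)$ and $S_2(q,\tau)$ are positive. The next two lemmas show that the history before $\tau_0$ gives high prices no advantage.

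\begin{lemma}\label{lem:firm2}
Up to time $\tau_0$, no profile is played in which all rivals of firm $2$ charge at least $q$. In particular, $S_2(p,\tau_0)=0$ for all $p\ge q$.
\end{lemma}

\begin{proof}
If such a profile $a$ is played at $\tau\le\tau_0$, then $Z(\tau)(a)>0$, and so $S_2(q,\tau)>0$. Thus $a_2$ has a positive score, which forces $a_2>c_2$. Hence $a\in H$, a contradiction.
\end{proof}

Define the continuous nondecreasing functions
\[
F(\tau)=\max_{p\ge q}S_1(p,\tau),\qquad G(\tau)=\max\big(\{0\}\cup\{S_1(p,\tau):p\in P,\ c_1<p<q\}\big).
\]

\begin{lemma}\label{lem:firm1}
We have $F(\tau_0)\le G(\tau_0)$. Moreover, $\max_pS_1(p,\tau)>F(\tau_0)$ for all $\tau>\tau_0$.
\end{lemma}

\begin{proof}
Let $\tau_1$ be the last time in $[0,\tau_0]$ at which $F\le G$. It exists because $F(0)=G(0)=0$. On $(\tau_1,\tau_0]$, firm $1$ plays only prices of at least $q$. No profile in $H$ is played there, so every played profile has a rival below $q$. Thus $F$ is constant on $[\tau_1,\tau_0]$, and $F(\tau_0)=F(\tau_1)\le G(\tau_1)\le G(\tau_0)$.

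Let $\tau>\tau_0$. If $G(\tau_0)=0$, then $S_1(q,\tau)>0=F(\tau_0)$. Otherwise $G(\tau_0)=S_1(p_0,\tau_0)$ for some $p_0<q$ with $\pi_1(p_0)>0$. In that case,
\[
S_1(p_0,\tau)\ge G(\tau_0)+\pi_1(p_0)\,Z(\tau)(H)>F(\tau_0).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:homogeneous}]
(a) If $z(H)=0$, every market price on $\supp z$ is below $q$. So assume $z(H)>0$, and let $r\ge q$ be the highest price that firm $1$ plays after $\tau_0$. It suffices to show that $r\le\bar p$.

By Lemma~\ref{lem:firm2}, every price above $r$ has score zero for firm $2$ from time $\tau_0$ on. Since $S_2(q,\tau)>0$ for $\tau>\tau_0$,
\begin{equation}\label{eq:range}
\text{firm $2$ plays only prices in $[q,r]$ after $\tau_0$.}
\end{equation}
When firm $1$ plays $r$ after $\tau_0$, the score of $r$ exceeds $S_1(r,\tau_0)$ by Lemma~\ref{lem:firm1}. So at some time $\tau>\tau_0$, firm $2$ plays a price of at least $r$. By \eqref{eq:range}, this price is $r$.

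Let $\nu$ be the mass that $Z(\tau)-Z(\tau_0)$ puts on profiles in which all rivals of firm $2$ charge at least $r$. Firm $1$ charges exactly $r$ in these profiles. By Lemma~\ref{lem:firm2},
\[
0<S_2(r,\tau)\le\tfrac12\,\nu\,\pi_2(r).
\]
If $r>q$, then also $S_2(r^-,\tau)\ge\nu\,\pi_2(r^-)$. Since $r$ is a best reply at time $\tau$, we get $\pi_2(r)>0$ and $\pi_2(r)\ge2\pi_2(r^-)$. In either case $r\le\bar p$.

(b) Suppose that $z(H)>0$, and keep the notation above. Assume that all rivals of firm $1$ charge at least $q$ after $\tau_0$, and let $p_0\in(c_1,q)$ attain $G(\tau_0)$. For $\tau>\tau_0$, Lemma~\ref{lem:firm1} and \eqref{eq:range} give
\[
S_1(r,\tau)\le G(\tau_0)+\tfrac12(\tau-\tau_0)\pi_1(r),\qquad S_1(p_0,\tau)=G(\tau_0)+(\tau-\tau_0)\pi_1(p_0).
\]
As $r$ is played after $\tau_0$, it follows that
\begin{equation}\label{eq:double}
\pi_1(r)\ge2\pi_1(p_0).
\end{equation}
Under the hypotheses of (b), the rivals always charge at least $q$, so $S_1(p,\tau)=\tau\pi_1(p)$ for all $p<q$. Since $\pi^*>\frac12\pi_1(q)>0$, we may take $p_0$ with $\pi_1(p_0)=\pi^*$. Then \eqref{eq:double} and $r\le\bar p$ contradict the assumed inequality. Hence $z(H)=0$. Firm $1$ therefore plays only prices below $q$, and as best replies they earn $\pi^*$.
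\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:auction}]
Here $q=c_2+h$, and Theorem~\ref{thm:homogeneous}(a) gives the upper bound. If firm $1$ has prices below $c_2-h$, they are strictly dominated by $c_2-h$, which always wins. This gives the lower bound.

Let $c_2-c_1\ge5h$, and suppose that $z(H)>0$. By \eqref{eq:range}, the only rival of firm $1$ charges at least $q$ after $\tau_0$. So \eqref{eq:double} applies, with some $p_0\in\{c_2-h,c_2\}$. It gives $c_2-c_1+2h\ge2(c_2-c_1-h)$, a contradiction. Thus $\tau_0=1$. By Lemma~\ref{lem:firm2}, firm $1$ plays only $c_2-h$ and $c_2$.

Firm $2$ then sells only at the profile $(c_2,c_2)$, where it gets half of the market. Let $\nu(\tau)$ be the mass that $Z(\tau)$ puts on profiles with $a_2=c_2$. Whenever firm $1$ plays $c_2$, comparison with $c_2-h$ gives
\[
(c_2-c_1)\big(\tau-\tfrac12\nu(\tau)\big)\ge(c_2-c_1-h)\tau,
\]
so $\nu(\tau)\le2h/(c_2-c_1)$. By continuity, this also holds at the supremum of these times. The profile $(c_2,c_2)$ gains no mass afterwards, so $z(c_2,c_2)\le2h/(c_2-c_1)$.
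\end{proof}

\subsection{Bertrand Competition with Linear and Logit Demand}

Let $x=x(z)\in\prod_i\Delta(\A_i)$ denote the marginals of $z$, and let $\delta_b$ be the point mass at $b$. The following lemma is the usual Lyapunov argument for chain transitive sets \citep[cf.][]{bhs}.

\begin{lemma}\label{lem:lyapunov}
Suppose that $u_i(b,z)=u_i(b,x_{-i})$ for all $i$, $b$, and $z$, where $x_{-i}$ is the product of the rivals' marginals. Let $\Phi$ be smooth on a neighborhood of $\prod_i\Delta(\A_i)$. Suppose that for every best reply $b$ to $x_{-i}$,
\[
\partial_{x_i}\Phi(x)\cdot(\delta_b-x_i)\ge0,
\]
with equality if and only if $x_i$ is a best reply to $x_{-i}$. Then the marginals of every point of a chain transitive set form a Nash equilibrium.
\end{lemma}

\begin{proof}
An equilibrium $x$ is a critical point of the restriction of $\Phi$ to the face whose relative interior contains $x$. By Sard's theorem, the values of $\Phi$ at equilibria form a null set.

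Along a step, the marginals of $Z(\tau)/\tau$ satisfy $\tau\dot x_i=\sigma_i-x_i$, where $\sigma_i$ is a mixture of best replies. So $\Phi$ is nondecreasing along every step. It strictly increases along a step that starts outside the closed set of equilibria.

Let $K$ be chain transitive, and suppose that $x(z)$ is not an equilibrium for some $z\in K$. Letting $\varepsilon\to0$ in Lemma~\ref{lem:compact} gives a step in $K$ that starts exactly at $z$. It ends at some $z'\in K$ with a larger value of $\Phi$. Choose a number $v$ strictly between the two values that is not an equilibrium value. Every step that starts with $\Phi\ge v$ ends with $\Phi>v$. By compactness, it ends with $\Phi\ge v+\eta$ for a fixed $\eta>0$. For small $\varepsilon$, every $\varepsilon$-chain from $z'$ therefore stays in $\{\Phi\ge v\}$ and cannot end within $\varepsilon$ of $z$. This contradicts chain transitivity.
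\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:differentiated}]
(a) By Theorem~\ref{thm:main}, it suffices to verify the hypotheses of Lemma~\ref{lem:lyapunov}. With linear demand, profit is affine in the rivals' prices, so only marginals matter. Let
\[
\Phi(x)=\E_{a\sim x}\Big[\sum_i(\alpha_i-\beta_ia_i)(a_i-c_i)+\frac\chi{n-1}\sum_{i<j}a_ia_j\Big].
\]
Then $\partial_{x_i}\Phi(x)\cdot(\delta_b-x_i)=u_i(b,x_{-i})-u_i(x)$, as required.

In a logit duopoly, only marginals matter because there is one rival. Prices at or below cost are strictly dominated, so they do not occur in $\Ali$ and we may delete them. Write $u_i(a)=f_i(a_i)Q(a)$, where $f_i(p)=(p-c_i)w_i(p)>0$ and $Q(a)=1/(w_0+w_1(a_1)+w_2(a_2))$. Define
\[
\Phi(x)=\ln\E_xQ-\ln\E_{x_1}[1/f_1]-\ln\E_{x_2}[1/f_2].
\]
Let $v=\max_pu_i(p,x_{-i})>0$. Then $\E_{x_{-i}}Q(p,\cdot)\le v/f_i(p)$, with equality exactly at the best replies. Hence $\E_xQ\le v\,\E_{x_i}[1/f_i]$, with equality if and only if $x_i$ is a best reply. For a best reply $b$,
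\[
\partial_{x_i}\Phi(x)\cdot(\delta_b-x_i)=\frac1{f_i(b)}\Big(\frac v{\E_xQ}-\frac1{\E_{x_i}[1/f_i]}\Big),
\]
which has the required sign and equality case.

(b) In both models, profit strictly increases in the own price up to a point $\psi_i(a_{-i})$ and strictly decreases afterwards. With linear demand, $\psi_i$ is affine and has Lipschitz constant $\chi/(2\beta_i)<\frac12$ in the maximum norm.

With logit demand, $\partial u_i/\partial a_i=d_i\big(1-(a_i-c_i)(1-d_i)/\mu\big)$, and $(a_i-c_i)(1-d_i)$ is strictly increasing for $a_i>c_i$. Put $V=w_0+\sum_{j\ne i}w_j(a_j)$. The first-order condition is $(\psi_i-c_i-\mu)/\mu=w_i(\psi_i)/V$. Taking logarithms and differentiating gives
\[
\Big(\frac1{\psi_i-c_i-\mu}+\frac1\mu\Big)\frac{\partial\psi_i}{\partial a_j}=\frac{w_j(a_j)}{\mu V}.
\]
Thus $\sum_{j\ne i}|\partial\psi_i/\partial a_j|\le1-w_0/V\le\kappa$ on $\prod_j[c_j,\infty)$. This set contains $\bar\A$, and $\psi$ maps it into itself. In both models, $\psi$ is therefore a $\kappa$-contraction with fixed point $p^*$.

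Let $r=\max_i\max_{b\in\bar\A_i}|b-p_i^*|$, and suppose that $r>\kappa r+h$. Say the maximum is attained at $b=p_i^*+r$; the other case is symmetric. The next lower grid price exists and exceeds $p_i^*+\kappa r\ge\psi_i(a_{-i})$ for all $a_{-i}\in\bar\A_{-i}$. It is thus strictly better than $b$ against all of $\bar\A_{-i}$, a contradiction. Hence $r\le h/(1-\kappa)$, and Corollary~\ref{cor:sets} applies.
\end{proof}

\subsection{Non-Convergence in a Supermodular Game}

\begin{proof}[Proof of Theorem~\ref{thm:supermodular}]
\emph{The game.} Index the rows and columns of $M$ by $0,1,2,3$ and those of $R$ by $1,2,3$:
\[
M=\begin{pmatrix}
0&0&0&0\\
\sqrt2&-20&-100&-6000\\
10\sqrt2&-600&-2000&-10000\\
100\sqrt2&-1000&-60000&-200000
\end{pmatrix},\qquad
R=\begin{pmatrix}2&1&6\\6&2&1\\1&6&2\end{pmatrix}.
\]
For $k,j\ge1$ we have $M_{k0}=10^{k-1}\sqrt2$ and $M_{kj}=-10^{k-1}R_{kj}10^j$. The differences of consecutive rows of $M$ are
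\[
(\sqrt2,-20,-100,-6000),\quad(9\sqrt2,-580,-1900,-4000),\quad(90\sqrt2,-400,-58000,-190000).
\]
Each is strictly decreasing. Consider the symmetric game in which action $k$ earns $M_{kj}$ against action $j$. If we reverse the order of the second player's actions, the game is strictly supermodular. We keep the original labels, and both players start with action $0$.

\emph{There are no ties.} Suppose that the players have chosen the same action in every round so far, and let $n_j$ count the rounds with action $j$. Action $0$ has score $0$. Action $k\ge1$ has score
\[
10^{k-1}(\sqrt2\,n_0-\ell_k),\qquad\text{where }\ell_k=\sum_{j\ge1}R_{kj}10^jn_j .
\]
Since $n_0\ge1$ and $\sqrt2$ is irrational, the four scores are distinct. Both players therefore have the same unique best reply, and play remains symmetric forever.

\emph{An invariant.} Let $\lambda=\min_{k\ge1}\ell_k$. We claim that always $\sqrt2\,n_0\le\lambda+\sqrt2$. This holds after the first round. Later, action $0$ is chosen only if $\sqrt2\,n_0<\lambda$, and it raises the left side by $\sqrt2$. The other actions only raise $\lambda$. This proves the claim.

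If an action $k\ge1$ is chosen, then $\ell_k<\sqrt2\,n_0\le\lambda+\sqrt2$ before the round, and $\ell_k$ grows by $2\cdot10^k$. So $\lambda$ grows by at most $\sqrt2+2\cdot10^k\le2.2\cdot10^k$. Action $0$ leaves $\lambda$ unchanged. Hence $\lambda\le2.2\sum_{j\ge1}10^jn_j$ at all times. This is a variant of the payoff comparison of \citet{mss}. Let $x$ be a limit point of the common marginal, and put $y_j=10^jx_j$ for $j\ge1$. Then
\begin{equation}\label{eq:invariant}
\min_k(Ry)_k\le2.2\,(y_1+y_2+y_3).
\end{equation}

\emph{No equilibrium satisfies \eqref{eq:invariant}.} Suppose that $(x,x)$ is a Nash equilibrium. If $x_0=0$, then action $0$ is the unique best reply to $x$, which is impossible. So $x_0>0$, and the equilibrium payoff is zero. Also $y\ne0$, because action $0$ is not a best reply to itself. It follows that $(Ry)_k\ge\sqrt2\,x_0$ for all $k\ge1$, with equality when $y_k>0$. Thus $y$ is supported on the minimizers of $Ry$.

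Read the indices $1,2,3$ cyclically. If $y$ does not have full support, there is $k$ with $y_k=0<y_{k+1}$. There are two cases:
\begin{itemize}
\item If $y_{k+2}=0$, then $(Ry)_k=y_{k+1}<2y_{k+1}=(Ry)_{k+1}$.
\item If $y_{k+2}>0$, then $(Ry)_{k+1}=2y_{k+1}+y_{k+2}<6y_{k+1}+2y_{k+2}=(Ry)_{k+2}$.
\end{itemize}
In both cases an index in the support of $y$ is not a minimizer. So $y$ has full support, and all entries of $Ry$ are equal. Each column of $R$ sums to $9$, so the common value is $3(y_1+y_2+y_3)$. This contradicts \eqref{eq:invariant}.

\emph{The remaining claims.} Label each player's actions by the prices $1,2,3,4$ in the supermodular order. Take zero costs and the demands $d_i(a)=(u_i(a)+\omega a_{-i})/a_i$. For a large constant $\omega$, demand is positive, decreasing in the own price, and increasing in the rival's price. Profit equals $u_i(a)+\omega a_{-i}$, so best replies and supermodularity are unchanged.

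Finally, the limit set of this fictitious play is chain transitive by Theorem~\ref{thm:main}. Proposition~\ref{prop:noregret} reproduces its marginals with mean-based no-regret algorithms.
\end{proof}

\end{document}
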